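\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathfrak{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\res}{{\restriction}}

\begin{document}

\title{Non-classical groups in excellent classes}
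\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hyttinen, Lessmann and Shelah studied a quasiminimal type $p$ and a type $q$ such that the realisations of $q$ create dependence among $n+1$ independent realisations of $p$, but not among $n$. They showed that $n\le 3$ and the associated group is one of three classical kinds, unless the monster model interprets a non-classical group. The existence of such groups was left open. We prove:
\begin{theo}
In excellent classes every $n\geq 1$ occurs, with a torsion-free nonabelian group. In $\omega$-stable homogeneous model theory, over countably many parameters, the classical conclusion always holds.
\end{theo}
The construction also gives a nonabelian quasiminimal group in every uncountable cardinality.
\end{abstract}

\maketitle

\section{Introduction}

A M\"obius transformation can take any three distinct points of the complex projective line to any other three. The cross-ratio prevents it from doing the same for four, and no algebraic group acting on a curve does better. Hrushovski \cite{Hr1} showed that the same bound governs the interaction of regular types in every stable first order theory. The base of this analysis is that one-dimensional connected groups are abelian, a principle which goes back to Reineke \cite{Re}.

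Hyttinen, Lessmann and Shelah \cite{HLS} carried the analysis over to stable homogeneous model theory and to excellent classes. We use their terminology, and the numbering of the arXiv version of their paper. Let $\C$ be the monster model, homogeneous in the first setting and full in the second. Let $p,q$ be unbounded complete types over $A$, with $p$ quasiminimal and with $A$ finite in the excellent case. Put $P=p(\C)$ and $Q=q(\C)$, and let $P'$ be the geometry of $P$. We say that $(p,q)$ has {\em level $n$} if
\begin{enumerate}
\item $\dim(\bar a/AC)=n$ for all independent $\bar a\in P^n$ and all $C\subseteq Q$;
\item $\dim(\bar a/AC)\le n$ for some independent $\bar a\in P^{n+1}$ and some $C\subseteq Q$.
\end{enumerate}
Here $C$ is finite in the homogeneous case and countable in the excellent case. The {\em binding group} consists of the permutations of $P'$ induced by $\aut(\C/AQ)$. In the excellent case one takes instead the permutations which, on each finite set and for each countable $C\subseteq Q$, agree with a member of $\aut(\C/AC)$. It is shown in \cite{HLS} that an element of the binding group is determined by its values on $n+1$ independent points.

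A group $H$ is {\em non-classical} if it is nonabelian and has an invariant pregeometry $\cl$, of infinite dimension $|H|$, such that $\aut(H/B)$ is transitive on $H\setminus\cl(B)$ for every finite $B$.

\begin{fact}[{\cite[Theorems 1.1 and 1.2]{HLS}}]\label{f:hls}
Let $(p,q)$ have level $n\ge1$, and let $G$ be the connected component of the binding group. Then $G$ is interpretable in $\C$. Either $G$ has an unbounded non-classical subgroup, or $n\le3$ and the action of $G$ on $P'$ is {\em classical}, that is:
\begin{itemize}
\item for $n=1$, the regular action of an abelian group;
\item for $n=2$, the affine action of $K^+\rtimes K^*$ on an algebraically closed field $K$;
\item for $n=3$, the action of $\PGL_2(K)$ on the projective line over such a field.
\end{itemize}
\end{fact}

The natural problem is whether the first alternative can be deleted. Question 2.12 of \cite{HLS} asks whether non-classical groups exist, and whether they arise in these two settings; see also \cite{Hy}. Later work extended the theory to simple finitary abstract elementary classes \cite{HyKe} and to quasiminimal classes \cite{HyKa}, \cite{Ka}, without settling this. The problem has also been posed for quasiminimal groups, that is, uncountable groups whose definable subsets are countable or cocountable \cite{Ma}, and for regular groups \cite{PiTa}. Gogacz and Krupi\'nski \cite{GoKr} stated the conjecture that quasiminimal groups are abelian. As a possible step towards a counterexample, they built an uncountable group with two conjugacy classes in which nontrivial elements have countable centralisers. Haykazyan \cite{Ha} proved that the pregeometry of a non-classical group cannot be locally modular.

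We settle the excellent case. The first alternative is needed for every $n$, and there is no bound on $n$ at all.

\begin{theorem}\label{t:A}
For every $n\geq1$ there is an excellent class, categorical in all uncountable cardinals, with a pair $(p,q)$ of level $n$ over the empty set such that every subgroup of bounded index in the binding group is torsion-free and nonabelian.
\end{theorem}

None of the three classical groups is both torsion-free and nonabelian. The case $n=1$ of the construction gives the following.

\begin{theorem}\label{t:B}
In every uncountable cardinality there is a quasiminimal non-classical group.
\end{theorem}

This refutes \cite[Conjecture 1]{GoKr}. A monster model of the theory of a quasiminimal group is a regular group (see \cite{GoKr}), so nonabelian regular groups exist as well.

In the homogeneous setting we obtain a result in the opposite direction.

\begin{theorem}\label{t:C}
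Let $\C$ be a large homogeneous model of a stable diagram, and let $(p,q)$ have level $n\geq 1$. Suppose that the diagram is $\omega$-stable and $A$ is countable, or that finite subsets of $P$ have closures of size less than $2^{\aleph_0}$ in $P$. Then $n\le3$ and the action of $G$ on $P'$ is classical.
\end{theorem}

Thus, among uncountably categorical classes, the bound $n\le 3$ holds for the homogeneous ones and fails for the excellent ones. We do not decide the stable homogeneous case with closures of size at least the continuum.

The examples are built by amalgamation, in the spirit of \cite{Hr2}, with linear algebra in place of a predimension. A group acts on a set. Each point has one differential and each group element has $n$, in a vector space over a skew field, and dimension means linear dimension of differentials. For a free group and $n=1$ this is Fox calculus, and the closure is the $L^2$-closure of Jaikin-Zapirain \cite{Ja}. The main difficulty is to show that the linear relations inside a closed set have their coefficients in the skew field generated by that set. For free groups this is contained in \cite{Ja}. We need it after arbitrary amalgamations, and use a different argument.

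There are four further sections, two algebraic and two model-theoretic. Section 2 constructs the skew fields. Section 3 introduces the differentials, and proves amalgamation and the uniqueness of generic elements. Section 4 proves Theorems \ref{t:A} and \ref{t:B}. Section 5 proves Theorem \ref{t:C} and can be read on its own.

\section{Skew fields attached to groups}

In this section and the next, {\em field} means skew field of characteristic $0$, and modules are left modules. We attach fields to groups by taking a coproduct of fields at each amalgamated product. This method comes from Lewin and Lewin and was developed in \cite{FiSa}; see also \cite{FGS}. In order to iterate it, we treat all coefficient fields at once.

An {\em $R$-field} is a field with a homomorphism from the ring $R$. It {\em inverts} a square matrix over $R$ if the image of the matrix is invertible. An $m\times m$ matrix is {\em full} if it does not factor through $R^{m-1}$. We use the following results on free ideal rings (firs).

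\begin{fact}[Cohn \cite{Co1}, \cite{Co2}]\label{f:cohn}
\
\begin{enumerate}
\item Two $R$-fields generated by $R$ are isomorphic over $R$ if and only if they invert the same matrices.
\item Over a fir $R$, submodules of free modules are free. Formally inverting all full matrices gives a field $U(R)\supseteq R$.
\item The following are firs: the ring coproduct of a family of fields over a common subfield, the tensor ring of a bimodule over a field, and a skew Laurent polynomial ring over a field.
\end{enumerate}
\end{fact}

So $U(R)$ inverts every matrix that some $R$-field inverts, and automorphisms of $R$ extend uniquely to $U(R)$. If $R\to R'$ is a homomorphism of firs and some $R'$-field contains $U(R)$, it follows that $U(R)\subseteq U(R')$. This applies in particular when $R$ is a retract of $R'$. We write $K_1\circ_{K_0}K_2$ for $U(K_1*_{K_0}K_2)$.

The next criterion belongs to the theory of Bergman and Dicks \cite{BeDi} and Schofield \cite{Sc}. We include a proof.

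\begin{lemma}\label{l:rec}
Let the field $K$ be generated by subfields $K_1,K_2\supseteq K_0$. The following are equivalent.
\begin{enumerate}
\item $K=K_1\circ_{K_0}K_2$.
\item Every $K_0$-linear map between $K$-spaces is the sum of a $K_1$-linear map and a $K_2$-linear map.
\item The natural map $K\otimes_{K_0}K\to (K\otimes_{K_1}K)\oplus(K\otimes_{K_2}K)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Conditions (2) and (3) are dual, since $\Hom_{K_i}(V,W)=\Hom_K(K\otimes_{K_i}V,W)$.

Let $R=K_1*_{K_0}K_2$. We claim that (2) holds if and only if $\Ext^1_R(V,W)=0$ for all $K$-spaces $V,W$. An extension of $V$ by $W$ has $K_i$-linear sections $s_i$. If $s_1-s_2=f_1+f_2$ as in (2), then $s_1-f_1=s_2+f_2$ is an $R$-linear section. Conversely, let $f:V\to W$ be $K_0$-linear. Let $K_1$ act diagonally on $W\oplus V$, and let $K_2$ act by the diagonal action conjugated by $(w,v)\mapsto(w+fv,v)$. If $v\mapsto(f_1v,v)$ is $R$-linear, then $f_1$ is $K_1$-linear and $f-f_1$ is $K_2$-linear.

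If (1) holds, full matrices act invertibly on any $R$-module extension of two $K$-spaces. So the extension is a $K$-space, and it splits.

Conversely, assume that $\Ext^1_R(K,K)=\Hom_K(\Tor_1^R(K,K),K)$ vanishes. As $R$ is hereditary, $\Tor_1^R(K,J)=0$ for every submodule $J$ of $K$. Let an $m\times m$ matrix over $R$ annihilate a nonzero column $v\in K^m$. Its rows lie in the kernel $N$ of the map $R^m\to J=\sum Rv_i$. The map $K\otimes_RN\to K^m$ is injective and not onto, so the free module $N$ has rank less than $m$. Hence the matrix is not full. So $K$ inverts all full matrices, which gives (1).
\end{proof}

\begin{lemma}\label{l:artin}
Let $K_1\subseteq K$ be fields, let $T\subseteq K_1$, and let $K_0$ be the centraliser of $T$ in $K_1$. Elements of $K$ which commute with $T$ and are left linearly independent over $K_0$ remain so over $K_1$.
\end{lemma}

\begin{proof}
Take a shortest relation $\sum a_kd_k=0$ over $K_1$, with $a_1=1$. For $t\in T$, the relation $\sum(ta_k-a_kt)d_k=0$ is shorter. So all $a_k$ lie in $K_0$.
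\end{proof}

Let $\Gamma$ be a group. A {\em $\Gamma$-field} is a field $E$ with an action $e\mapsto{}^\gamma e$ of $\Gamma$ by automorphisms. In the skew group ring $E*\Gamma$ we have $\gamma e={}^\gamma e\,\gamma$.

\begin{definition}
A {\em system} on $\Gamma$ assigns to each $\Gamma$-field $E$ an $E*\Gamma$-field $E(\Gamma)$, generated by $E*\Gamma$, so that every equivariant embedding $E\to E'$ extends to an embedding $E(\Gamma)\to E'(\Gamma)$ over $\Gamma$. If $H\le\Gamma$ and $E_0\subseteq E$ is an $H$-invariant subfield, then $E_0(H)$ denotes the subfield generated by $E_0$ and $H$. We put $D_H=\QQ(H)$.
\end{definition}

\begin{lemma}\label{l:res}
Every $H$-field $E_0$ embeds equivariantly in a $\Gamma$-field, and $E_0(H)$ does not depend on the embedding. Thus a system on $\Gamma$ restricts to a system on $H$.
\end{lemma}

\begin{proof}
For existence, take the field coproduct over $\QQ$ of copies of $E_0$ indexed by $\Gamma/H$, with the induced action.

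Two $\Gamma$-fields embed in their coproduct. So it is enough to consider an $H$-equivariant isomorphism $\sigma:E_1\to E_2$ between $H$-invariant subfields of one $\Gamma$-field $E$. Adjoin to $E$ elements $s_{\gamma H}$, subject to $s_{\gamma H}\,{}^\gamma e={}^\gamma(\sigma e)\,s_{\gamma H}$ for $e\in E_1$. This gives a tensor ring $R$ on which $\Gamma$ acts, so $E'=U(R)$ is a $\Gamma$-field. In $E'(\Gamma)$, conjugation by $s_H$ extends $\sigma$ and fixes $H$.
\end{proof}

By Fact \ref{f:cohn}(1), a system is determined by its values for finitely generated subgroups and countable fields. In particular it can be coded by a set.

\begin{lemma}\label{l:coset}
Given a system on $\Gamma$, elements $\gamma_k$ lying in distinct cosets $\gamma_kH$ are right linearly independent over $E(H)$. Hence $E*\Gamma$ embeds in $E(\Gamma)$, the group $\Gamma$ is torsion-free, and the only system on $\ZZ$ is given by Ore fields of fractions.
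\end{lemma}

\begin{proof}
Extend $E$ by commuting central indeterminates $t_x$, for $x\in\Gamma/H$, permuted by $\Gamma$. Then $t_H$ commutes with $E(H)$. Multiplying a relation $\sum\gamma_ka_k=0$ on the right by $t_H^m$ gives $\sum t_{\gamma_kH}^m\gamma_ka_k=0$. Now invert a Vandermonde matrix. For the last sentence take $H=1$.
\end{proof}

Given subfields $E_x$ of $E$, for $x\in X$, let $E\langle t_x;E_x\rangle$ be the ring obtained by freely adjoining elements $t_x$ that commute with $E_x$. It is the tensor ring of $\bigoplus_x E\otimes_{E_x}E$. Suppose that $E$ is a $\Gamma$-field, that $X$ is a $\Gamma$-set and that ${}^\gamma E_x=E_{\gamma x}$. Then $\Gamma$ acts on $S=E\langle t_x;E_x\rangle$ by ${}^\gamma t_x=t_{\gamma x}$. We call the $\Gamma$-field $E'=U(S)$ a {\em free extension} of $E$.

\begin{definition}
A system on $\Gamma$ is {\em free} if, for every free extension $E'=U(S)$ of a $\Gamma$-field $E$, the field $E'(\Gamma)$ inverts every matrix over $S*\Gamma$ which is inverted by some $S*\Gamma$-field containing $E(\Gamma)$.
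\end{definition}

Here and below, containments respect the generating rings. Choose representatives $x_i$ of the orbits in $X$, with stabilisers $\Gamma_i$. The $S*\Gamma$-fields containing $E(\Gamma)$ are exactly the fields over the fir
\begin{equation}\label{e:R}
R'=E(\Gamma)\langle t_{x_i};E_{x_i}(\Gamma_i)\rangle ,
\end{equation}
and $E'(\Gamma)$ is one of them. So $U(R')$ inverts every matrix over $S*\Gamma$ that $E'(\Gamma)$ inverts, and freeness says that $E'(\Gamma)=U(R')$.

\begin{lemma}\label{l:cent}
Let $\Gamma$ have a free system and let $H\le\Delta\le\Gamma$. Let $E$ be a $\Delta$-field and $E_0$ an $H$-invariant subfield. Let $E'$ be the free extension of $E$ indexed by $\Delta/H$, with subfields ${}^\delta E_0$, and put $t=t_H$. Then the map
\[
E(\Delta)\otimes_{E_0(H)}E(\Delta)\to E'(\Delta),\qquad a\otimes b\mapsto atb,
\]
is injective. In particular, the centraliser of $t$ in $E(\Delta)$ is $E_0(H)$.
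\end{lemma}

\begin{proof}
For $\Delta=\Gamma$, the domain is the degree one part of the tensor ring \eqref{e:R}, which embeds in $U(R')=E'(\Gamma)$. In general, embed $E$ in a $\Gamma$-field $\hat E$, and form the corresponding free extension $U(\hat S)$ indexed by $\Gamma/H$. The field $\hat E\circ_EE'$ is an $\hat S$-field, if the additional variables are sent to $0$. So $E'\subseteq U(\hat S)$, and the first case applies, by Lemma \ref{l:res}.
\end{proof}

For a $\QQ\Gamma$-module $L$, let $E_L$ be the $\Gamma$-field obtained by applying $U$ to the tensor algebra of $L$ over $\QQ$.

\begin{lemma}\label{l:three}
Let $\Gamma$ have a free system and let $\Delta\le\Gamma$.
\begin{enumerate}
\item For every $\Gamma$-field $E$, multiplication $E\otimes_\QQ D_\Gamma\to E(\Gamma)$ is injective.
\item Let $\tau\in L$ have a linearly independent $\Delta$-orbit, and stabiliser $H$ in $\Delta$. Then, in $E_L(\Gamma)$, the elements of $D_\Delta$ commuting with $\tau$ are those of $D_H$.
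\item If $\Delta=\Delta_1*_{\Delta_0}\Delta_2$, then $E(\Delta)=E(\Delta_1)\circ_{E(\Delta_0)}E(\Delta_2)$ for every $\Delta$-field $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Make $\omega$ successive free extensions of $E$, each by one $\Gamma$-fixed variable $t_k$ with associated subfield $\QQ$. In their union, the centraliser of all the $t_k$ is $\QQ$. Since $D_\Gamma$ commutes with the $t_k$, Lemma \ref{l:artin} applies.

(2) The orbit of $\tau$ generates a retract of the tensor algebra. So the subfield which it generates is the free extension of $\QQ$ indexed by $\Delta/H$. Apply Lemma \ref{l:cent}.

(3) Take the free extension of $E$ by variables commuting with all of $E$, indexed by the vertices of the Bass--Serre tree. Let $t_1,t_2$ be the variables at the ends of the base edge, and let $t=t_1-t_2$. The translates of $t$ correspond to the edges of a tree, so they are linearly independent over $\QQ$. As in (2), they generate over $E$ the free extension indexed by $\Delta/\Delta_0$. By Lemma \ref{l:cent}, the map $a\otimes b\mapsto at_1b-at_2b$ is injective on $E(\Delta)\otimes_{E(\Delta_0)}E(\Delta)$. Since $t_i$ commutes with $E(\Delta_i)$, this map factors through the one in Lemma \ref{l:rec}(3).
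\end{proof}

We now show that there are enough free systems.

\begin{proposition}\label{p:sys}
The systems on the trivial group and on $\ZZ$ are free, and a union of a chain of free systems is free. Free systems on $\Gamma_1$ and $\Gamma_2$ which agree on a common subgroup $\Gamma_0$ extend to a free system on $\Gamma=\Gamma_1*_{\Gamma_0}\Gamma_2$.
\end{proposition}

\begin{proof}
The assertions on the trivial group and on chains follow from the definition. For $\ZZ$, the field $U(R')$ of \eqref{e:R} inverts all full matrices over $S$. So it is an $E'*\ZZ$-field, and inverts no more than $U(E'*\ZZ)=E'(\ZZ)$.

For the amalgam, put $E(\Gamma)=E(\Gamma_1)\circ_{E(\Gamma_0)}E(\Gamma_2)$. To see that this is a system, let $E\subseteq E'$ be $\Gamma$-fields. Make $\omega$ successive free extensions of $E'$, each by one $\Gamma$-fixed variable, with associated subfield alternately $E$ and $E'$. Let $\hat E$ be the union and put $\hat K=\hat E(\Gamma)$. It suffices to show, for $F=E$ and for $F=E'$, that the subfield $K$ of $\hat K$ generated by $F*\Gamma$ is $F(\Gamma)$.

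Let $T$ be the set of variables associated with $F$. They commute with $K$. By Lemma \ref{l:cent}, applied in $\Gamma_1$ with $H=\Delta=\Gamma_0$, their centraliser in $\hat E(\Gamma_0)$ is $F(\Gamma_0)$. So the first of the maps
\[
K\otimes_{F(\Gamma_0)}K\longrightarrow \hat K\otimes_{\hat E(\Gamma_0)}\hat K\longrightarrow\bigoplus_{i=1,2}\hat K\otimes_{\hat E(\Gamma_i)}\hat K
\]
is injective by Lemma \ref{l:artin}. The second is injective by Lemma \ref{l:rec}. The composite factors through $\bigoplus_i K\otimes_{F(\Gamma_i)}K$, so Lemma \ref{l:rec} gives $K=F(\Gamma)$.

For freeness, let $E'=U(S)$ be a free extension of $E$, and consider $U(R')$. Over $S*\Gamma_i$ it inverts all that $E'(\Gamma_i)$ inverts. It inverts no more, because the system on $\Gamma_i$ is free. So $U(R')$ contains $E'(\Gamma_1)$ and $E'(\Gamma_2)$, and is a field over their ring coproduct over $E'(\Gamma_0)$. Hence it inverts no more matrices over $S*\Gamma$ than $E'(\Gamma)$ does.
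\end{proof}

Let $\Gamma$ have a free system. Call $H\le\Gamma$ {\em split} if $\Ext^1_{\QQ H}(V,W)=0$ for all $D_H$-spaces $V,W$. Equivalently, $H^1(H,\Hom_\QQ(V,W))=0$ for all such spaces.

\begin{lemma}\label{l:split}
Cyclic subgroups are split. If $H$ is the union of a chain of split subgroups, or $H=H_1*_{H_0}H_2$ with $H_1$ and $H_2$ split, then $H$ is split.
\end{lemma}

\begin{proof}
For cyclic $H$, nonzero elements of $\QQ H$ act invertibly on any extension of two $D_H$-spaces. For chains, note that being split is equivalent to $\Tor_1^{\QQ H}(D_H,D_H)=0$, and that $\Tor$ commutes with direct limits. In the last case, an extension has $\QQ H_i$-linear sections $s_i$. Their difference is $\QQ H_0$-linear, hence $D_{H_0}$-linear. By Lemmas \ref{l:three}(3) and \ref{l:rec}, it equals $f_1+f_2$ with $f_i$ linear over $D_{H_i}$. Then $s_1-f_1$ is a $\QQ H$-linear section.
\end{proof}

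\section{Group actions carrying a pregeometry}

Fix $n\ge1$. An {\em action} $M=(G,\Omega)$ is a group $G$ with a $G$-set $\Omega$, whose members are called {\em points}. As a set, $M$ is the disjoint union of $G$ and $\Omega$. Let $F$ be the free group on symbols $\lambda_{x,j}$, for $x\in\Omega$ and $1\le j\le n$, and put
\[
\Gamma=F\rtimes G,\qquad g\lambda_{x,j}g^{-1}=\lambda_{gx,j}.
\]
A {\em part} $S=(G_S,\Omega_S)$ of $M$ is a subgroup together with a set of points invariant under it. It defines subgroups $F_S\le F$ and $\Gamma_S\le\Gamma$.

\begin{definition}
An {\em admissible action} is an action together with a free system on $\Gamma$ for which $G$ and $\Gamma$ are split. We write $D=D_\Gamma$ and $D_S=D_{\Gamma_S}$.
\end{definition}

By Proposition \ref{p:sys} and Lemma \ref{l:split}, the actions $(\ZZ,\emptyset)$ and $(1,\{x\})$ can be made admissible. From now on $M$ is admissible. For a $D$-space $W$ and $u\in W^n$, put $\lambda_x\cdot u=\sum_j\lambda_{x,j}u_j$.

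\begin{definition}
A {\em motion} of $M$ in $W$ is a pair of maps $c:G\to W^n$ and $b:\Omega\to W$ such that
\begin{equation}\label{e:motion}
c(gh)=c(g)+g\,c(h),\qquad b(gx)=g\,b(x)+\lambda_{gx}\cdot c(g).
\end{equation}
\end{definition}

These identities say that $g*u=gu+c(g)$ is an action of $G$ on $W^n$, and that the hyperplanes $\Pi_x=\{u:\lambda_x\cdot u=b(x)\}$ satisfy $g*\Pi_x=\Pi_{gx}$.

Let $V=V(M)$ be the $D$-space carrying the universal motion. It is generated by vectors $dx$ and by the entries of $n$-tuples $dg$, subject to \eqref{e:motion}. For $A\subseteq M$, let $dA$ be the family of these generators indexed by $A$, and let $\spn A$ be its $D$-span. Put
\[
\dim(A/B)=\dim_D\big(\spn{A\cup B}/\spn B\big),\qquad [A]=\{a\in M:\spn a\subseteq\spn A\}.
\]
The sets $[A]$ are parts, and we call them {\em closed}. They define a pregeometry on $\Omega$, which gives a meaning to independent sets of points.

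\begin{lemma}\label{l:calc}
Let $g,h\in G$ and $B\subseteq M$.
\begin{enumerate}
\item If $\bar x$ consists of $n$ distinct points, then $\spn{\bar x,g}=\spn{\bar x,g\bar x}$.
\item If $\dim(g,h/B)=2n$, then $gh\ne hg$.
\item If $g\neq1$ and $\dim(h,x/B,g)=n+1$, then $hx$ and $hgx$ are independent over $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{e:motion}, it is enough that the matrix $(\lambda_{gx_i,j})$ be invertible. In Gaussian elimination, each pivot is a generator of $F$ minus an element of the field generated by the other generators. It is nonzero by Lemma \ref{l:coset}.

(2) If $gh=hg$, then $(1-h)dg=(1-g)dh$.

(3) Modulo $\spn{B,g}$, the two differentials are $h\,dx+\lambda_{hx}\cdot dh$ and $hg\,dx+\lambda_{hgx}\cdot dh$. If the second is a multiple of the first, the factor is $\gamma=hgh^{-1}$. Then $\gamma\lambda_{hx,1}=\lambda_{hgx,1}=\gamma\lambda_{hx,1}\gamma^{-1}$, so $g=1$.
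\end{proof}

\begin{definition}
A part $S$ is {\em rational} if the $D$-linear relations among $dS$ are spanned by relations with coefficients in $D_S$. An {\em isomorphism} between rational parts is an isomorphism of actions which preserves the restricted systems and these relations. An {\em embedding} of admissible actions is an isomorphism onto a rational part.
\end{definition}

If $V_S$ is the $D_S$-span of $dS$, rationality says that $D\otimes_{D_S}V_S\to V$ is injective. Embeddings preserve dimension and take rational parts to rational parts.

\begin{proposition}\label{p:amalg}
Let $M_1$ and $M_2$ be admissible actions with a common rational part $S$, identified by an isomorphism. Their pushout $M$ over $S$ can be made admissible, in such a way that $M_1$ and $M_2$ embed in $M$ and $V(M)$ is the pushout of $D\otimes V(M_1)$ and $D\otimes V(M_2)$ over $D\otimes V_S$. The union of a chain of embeddings is admissible, and each member of the chain embeds in it.
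\end{proposition}

\begin{proof}
The group of $M$ is $G=G_1*_{G_S}G_2$, and $\Omega$ is the pushout of the induced $G$-sets. Comparing presentations gives $\Gamma=\Gamma_1*_{\Gamma_S}\Gamma_2$. Since $\Gamma_i$ injects into $\Gamma$, the set $\Omega_i$ injects into $\Omega$. Proposition \ref{p:sys} and Lemma \ref{l:split} make $M$ admissible.

A map $c$ as in \eqref{e:motion} is the same as a pair of such maps on $G_1$ and $G_2$ agreeing on $G_S$. Given $c$, a map $b$ is an equivariant section of $\Omega\times W\to\Omega$, where $g(x,w)=(gx,gw+\lambda_{gx}\cdot c(g))$. So a motion of $M$ is a pair of motions of $M_1$ and $M_2$ agreeing on $S$. This gives the description of $V(M)$. Both maps from $D\otimes V_S$ are injective by rationality, so both spaces $D\otimes V(M_i)$ inject into the pushout.

For chains, use the same two results of Section 2, and the fact that $V$ commutes with direct limits.
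\end{proof}

Our next goal is that closed parts are rational. The tool is a product of two motions. The usual Leibniz rule does not give a motion, and we correct it twice, using first that $G$ is split and then that $\Gamma$ is split.

\begin{lemma}\label{l:prod}
Let $(\tilde c,\tilde b)$ be a motion in $\tilde V$, with hyperplanes $\tilde\Pi_x$. Let $L$ be a $\QQ\Gamma$-module, and let $\varphi:\tilde V^n\to L$ be a $\QQ$-affine map such that
\[
\varphi(g*v)={}^g\varphi(v)\quad\text{for all $g$ and $v$},\qquad\text{and}\qquad \lambda_{x,j}\text{ fixes }\varphi(v)\quad\text{for }v\in\tilde\Pi_x .
\]
Put $\tau=\varphi(0)$. For every motion $(c,b)$ in a space $W$, there are a motion $(c',b')$ in $W'=E_L(\Gamma)\otimes_DW$ and a $\QQ$-linear map $\nu:\tilde V^n\to W'^n$ such that
\[
c'(g)={}^g\tau\,c(g)+\nu(\tilde c(g)),\qquad\text{and}\qquad b'(x)=\tau\, b(x)\quad\text{whenever }\tilde b(x)=0 .
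\]
In particular $c'(g)=\tau\,c(g)$ whenever $\tilde c(g)=0$.
\end{lemma}

\begin{proof}
Let $\ell$ be the linear part of $\varphi$; it is $G$-equivariant. The map sending $g$ to the function $v\mapsto\ell(v)c(g)$ is a cocycle of $G$ in $\Hom_\QQ(\tilde V^n,W'^n)$. As $G$ is split, there is a $\QQ$-linear map $\mu$ with
\begin{equation}\label{e:mu}
g\mu(v)-\mu(gv)=\ell(gv)\,c(g).
\end{equation}
For $v\in\tilde V^n$ and $u\in W^n$, put $m(v,u)=\varphi(v)u+\mu(v)\in W'^n$. Then \eqref{e:mu} gives
\begin{equation}\label{e:m}
m(g*v,g*u)=g\,m(v,u)+{}^g\tau\,c(g)+\mu(\tilde c(g)).
\end{equation}
For $v\in\tilde\Pi_x$ and $u\in\Pi_x$, the elements $\lambda_{x,j}$ commute with $\varphi(v)$, so
\begin{equation}\label{e:hyp}
\lambda_x\cdot m(v,u)=\varphi(v)\,b(x)+\lambda_x\cdot\mu(v).
\end{equation}
This is an affine function of $v\in\tilde\Pi_x$. Let $\psi_x$ be its linear part, which is defined on $\{v:\lambda_x\cdot v=0\}$. By \eqref{e:m}, $\psi_{gx}(gv)=g\psi_x(v)$. Extend $\psi_x$ by zero on the complement $\tilde V\times\{0\}^{n-1}$, and write $\psi_x(v)=\sum_j\psi_{x,j}(v_j)$. Then $\psi_{gx,j}=g\psi_{x,j}g^{-1}$.

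It follows that $\Gamma$ acts on $W'\oplus\tilde V$, with $G$ acting diagonally and
\[
\lambda_{x,j}(w,v)=(\lambda_{x,j}w+\psi_{x,j}(v),\,\lambda_{x,j}v).
\]
As $\Gamma$ is split, there is a $\QQ\Gamma$-linear section $v\mapsto(\theta v,v)$. Thus $\theta$ is $G$-equivariant, and $\lambda_{x,j}\theta+\psi_{x,j}=\theta\lambda_{x,j}$.

Replace $\mu$ by $\nu(v)=\mu(v)+(\theta v_1,\dots,\theta v_n)$, and change $m$ accordingly. Equations \eqref{e:mu}--\eqref{e:hyp} remain true. The linear part of \eqref{e:hyp} is now $\theta(\lambda_x\cdot v)=0$. So $\lambda_x\cdot m$ has a constant value $b'(x)$ on $\tilde\Pi_x\times\Pi_x$. With $c'$ as in the statement, \eqref{e:m} reads $m(g*v,g*u)=g\,m(v,u)+c'(g)$, and both identities \eqref{e:motion} follow for $(c',b')$. If $\tilde b(x)=0$, take $v=0$ in \eqref{e:hyp}.
\end{proof}

\begin{theorem}\label{t:rat}
Every closed part of an admissible action is rational.
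\end{theorem}

\begin{proof}
Let $S$ be closed, and let $(\tilde c,\tilde b)$ be the induced motion in $\tilde V=V/\spn S$. It vanishes exactly on $S$, and every motion vanishing on $S$ factors through it. Choose a basis $(\xi_k)$ of $\spn S$ from $dS$, and let $\xi=\sum\alpha_k\xi_k$ be a member of $dS$. We must show that $\alpha_k\in D_S$.

Given $L$ and $\varphi$ as in Lemma \ref{l:prod}, apply that lemma to the universal motion. We get a $D$-linear map $V\to E_L(\Gamma)\otimes_DV$ which multiplies each member of $dS$ by $\tau$. Hence $\sum\alpha_k\tau\xi_k=\tau\xi=\sum\tau\alpha_k\xi_k$, so that
\begin{equation}\label{e:comm}
\alpha_k\tau=\tau\alpha_k\quad\text{for all }k.
\end{equation}
We use this for two modules.

{\em First module.} Let $L_1=\QQ\oplus\tilde V^n$. Let $F$ act trivially, and put ${}^g(r,v)=(r,gv+r\tilde c(g))$. Let $\varphi(v)=(1,v)$. The stabiliser of $\tau$ is $\Delta=F\rtimes G_S$.

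We claim that the orbit of $\tau$ is linearly independent. Otherwise take a shortest relation $\sum r_i\,{}^{g_i}\tau=0$ among distinct members of the orbit. It has at least two terms, and $\sum r_i\tilde c(g_i)=0$. Apply Lemma \ref{l:prod} with $(c,b)=(\tilde c,\tilde b)$. The new motion vanishes on $S$, so it factors through $\tilde V$. Therefore
\[
0=\sum r_i\,c'(g_i)=\sum r_i\,{}^{g_i}\tau\,\tilde c(g_i).
\]
By Lemma \ref{l:three}(1), $\sum r_i\,{}^{g_i}\tau\otimes\tilde c(g_i)=0$ in $L_1\otimes_\QQ\tilde V^n$. Take a $\QQ$-linear functional on $\tilde V^n$ whose values $s_i$ at $\tilde c(g_i)$ satisfy $s_1\neq s_2$. Then $\sum r_i(s_i-s_1)\,{}^{g_i}\tau=0$ is a shorter nontrivial relation. This proves the claim. By \eqref{e:comm} and Lemma \ref{l:three}(2), $\alpha_k\in D_\Delta$.

{\em Second module.} Let $N$ be the rational vector space with basis $e_{x,j}$, permuted by $G$ through $x$, and let
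\[
L_2=L_1\oplus(\QQ F\otimes_\QQ N\otimes_\QQ\tilde V).
\]
Let $G$ act on $L_1$ as before, and diagonally on the second summand, using conjugation on $\QQ F$. Let $F$ act on the second summand by left multiplication in $\QQ F$, and put
\[
{}^{\lambda_{x,j}}(r,v)=(r,v)+1\otimes e_{x,j}\otimes(\lambda_x\cdot v-r\tilde b(x)).
\]
By \eqref{e:motion} this defines an action of $\Gamma$. Again $\varphi(v)=(1,v)$ satisfies the hypotheses of Lemma \ref{l:prod}.

An element of $\QQ F$ can be written uniquely as $r+\sum a_{x,j}(\lambda_{x,j}-1)$, with $r\in\QQ$ and $a_{x,j}\in\QQ F$. It sends $\tau$ to $r\tau-\sum a_{x,j}\otimes e_{x,j}\otimes\tilde b(x)$. So the annihilator of $\tau$ is the left ideal generated by the $\lambda_{x,j}-1$ with $x\in\Omega_S$. As $G_S$ fixes $\tau$, the $\Delta$-orbit of $\tau$ is linearly independent, and the stabiliser in $\Delta$ is $\Gamma_S$. By \eqref{e:comm} and Lemma \ref{l:three}(2), $\alpha_k\in D_S$.
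\end{proof}

We turn to the uniqueness of independent amalgams. A pair $(S_1,S_2)$ of rational parts, with intersection $S_0$, is {\em free} if
\[
S_1\cap[S_2]=S_0\qquad\text{and}\qquad\spn{S_1}\cap\spn{S_2}=\spn{S_0}.
\]
The idea of differentiating a shortest relation, used in the next proof, is that of Peterson and Thom \cite{PeTh}.

\begin{proposition}\label{p:free}
The part $S$ generated by a free pair $(S_1,S_2)$ is rational, and is the pushout of $S_1$ and $S_2$ over $S_0$. Let $(S_1',S_2')$ be another free pair. Then isomorphisms $S_1\to S_1'$ and $S_2\to S_2'$ which agree on $S_0$, and map it onto $S_0'$, extend to an isomorphism $S\to S'$.
\end{proposition}

\begin{proof}
Write $S_i=(G_i,\Omega_i)$. Let $(c,b)$ be the induced motion in $V/\spn{S_2}$. It vanishes on $S_2$, and at no element of $S_1\setminus S_0$. Let $W$ be the image of $V_{S_1}$. Since $S_1$ is rational and the pair is free, $D\otimes_{D_{S_1}}W$ embeds in $V/\spn{S_2}$. By Lemma \ref{l:coset},
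\begin{equation}\label{e:direct}
\text{the sum of the subspaces $\gamma W$, for $\gamma\in\Gamma/\Gamma_{S_1}$, is direct.}
\end{equation}

Suppose that $G_1*_{G_0}G_2\to G$ is not injective. A shortest nontrivial element of the kernel can be taken in the form $g_1h_1\cdots g_kh_k$, with $g_i\in G_1\setminus G_0$ and $h_i\in G_2\setminus G_0$. The prefixes $w_i=g_1h_1\cdots g_{i-1}h_{i-1}$ lie in distinct cosets of $G_1$ in $G$, or there would be a shorter element of the kernel. Applying $c$ gives $\sum w_ic(g_i)=0$, which contradicts \eqref{e:direct}.

Next suppose that two points of the pushout have the same image. Then some equation $g_1\cdots g_mx=y$, with $g_i\in G_1\cup G_2$ and $x,y\in\Omega_1\cup\Omega_2$, holds in $M$ but not in the pushout. Take $m$ least. Then $m\geq1$, and the letters lie alternately in $G_1\setminus G_0$ and $G_2\setminus G_0$. Moreover $x\notin\Omega_i$ if $g_m\in G_i$, and $y\notin\Omega_i$ if $g_1\in G_i$. Now put $w_i=g_1\cdots g_i$. We have
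\[
b(y)=w_m b(x)+\sum_{g_i\in G_1}\lambda_y\cdot w_{i-1}c(g_i).
\]
The term $b(y)$ is nonzero only if $y\notin\Omega_2$, and then $g_1\in G_2$. The term $w_mb(x)$ is nonzero only if $x\notin\Omega_2$, and then $g_m\in G_2$. So, by the previous paragraph, the coefficients of the different terms present project to distinct cosets of $G_1$ in $G$. By \eqref{e:direct}, each term vanishes. Hence $y\in\Omega_2$, so $g_1\in G_1$, so $y\notin\Omega_1$. The elements $\lambda_{y,j}$ therefore lie in distinct cosets of $\Gamma_{S_1}$. Now $\lambda_y\cdot c(g_1)=0$ and \eqref{e:direct} give $c(g_1)=0$, a contradiction.

So $S$ is the pushout, and $\Gamma_S=\Gamma_{S_1}*_{\Gamma_{S_0}}\Gamma_{S_2}$. By Lemma \ref{l:three}(3), the system on $\Gamma_S$ is determined by the systems on the factors. The identities \eqref{e:motion} express $dS$ in terms of $dS_1$ and $dS_2$, with coefficients in $\QQ\Gamma_S$. Finally, since $\spn{S_1}\cap\spn{S_2}=\spn{S_0}$, every linear relation among $dS_1\cup dS_2$ is the sum of a relation among $dS_1$ and one among $dS_2$. The remaining assertions follow.
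\end{proof}

\begin{corollary}\label{c:gen}
Let $f:S\to S'$ be an isomorphism of rational parts. Let $a,a'$ be points with $a\notin[S]$ and $a'\notin[S']$, or group elements with $\dim(a/S)=\dim(a'/S')=n$. Then the parts generated by $S,a$ and by $S',a'$ are rational, and $f$ extends to an isomorphism between them sending $a$ to $a'$.
\end{corollary}

\begin{proof}
Let $S_1$ be the part generated by $a$. If $a$ is a group element, then $d(a^k)=(a^k-1)(a-1)^{-1}da$. So in both cases $S_1$ is rational, and $(S_1,S)$ is a free pair with trivial intersection. The group $\Gamma_{S_1}$ is free of finite rank, so its system is determined by Lemmas \ref{l:coset} and \ref{l:three}(3). The same holds for $a'$, and Proposition \ref{p:free} applies.
\end{proof}

\section{The excellent case}

We first build an admissible action with many automorphisms. We then turn it into a countable atomic model in which closures cannot grow.

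Start with the pushout of $(\ZZ,\emptyset)$ and $n$ one-point actions over the trivial part. Let $g$ generate $\ZZ$, let $x_0,\dots,x_{n-1}$ be the given points, and put $x_{n+j}=gx_j$. Call this action $M_{2n}$. By Lemma \ref{l:calc}(1), the vectors $dx_j$, for $j<2n$, form a basis of $V(M_{2n})$.

Suppose that $M_i$ has been built, with basis $dx_j$ for $j<i$. Consider an isomorphism between two rational parts of $M_i$. By Corollary \ref{c:gen} we can enlarge it until its domain and range span $V(M_i)$. Amalgamating a copy of $M_i$ along it then extends it to an embedding of $M_i$, and does not increase the dimension. Do this in turn for all such isomorphisms, using Proposition \ref{p:amalg}. Then adjoin one free point $x_i$. The result is $M_{i+1}$.

Let $M=(G,\Omega)$ be the union of the $M_i$. A subset of $M$ is {\em small} if it lies in some $M_i$. Let $\Sigma_0$ be the group of automorphisms of $M$ which, together with their inverses, take small sets to small sets. By back and forth, every isomorphism between small rational parts extends to a member of $\Sigma_0$.

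By a {\em basis} of $M$ we mean a maximal independent set of points $X$ which differs from $\{x_j:j<\omega\}$ in finitely many elements. Then $X_i=X\cap M_i$ spans $V(M_i)$ for all large $i$.

\begin{definition}
A bijection between subsets of $M$ is {\em coherent} if it and its inverse agree with a member of $\Sigma_0$ on each small set. A set $U\subseteq M$ is {\em isolating} if for every small $N$ there is a small $A\subseteq U$ with the following property: whenever $\sigma\in\Sigma_0$ fixes $A$ pointwise, $(\sigma\res N)\cup\id_U$ is a coherent bijection.
\end{definition}

The union of an isolating set and a small set is isolating.

\begin{lemma}\label{l:ext}
A coherent bijection $f:U\to U'$ between isolating sets extends to a member of $\Sigma_0$.
\end{lemma}

\begin{proof}
Given a small set $N$, choose $A\subseteq U$ as in the definition, and $\sigma\in\Sigma_0$ extending $f\res A$. We claim that $f\cup(\sigma\res N)$ is coherent. Let $A\subseteq A'\subseteq U$ with $A'$ small, and let $\sigma'\in\Sigma_0$ extend $f\res A'$. Then $\sigma'^{-1}\sigma$ fixes $A$, so it agrees on $N$ with some $\rho\in\Sigma_0$ fixing $A'$. Now $\sigma'\rho$ agrees with $\sigma$ on $N$ and with $f$ on $A'$, which proves the claim. The new domain and range are isolating, so we can continue back and forth through the $M_i$.
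\end{proof}

The inductive step of the next proof is the commutator argument of Bays, Hart, Hyttinen, Kes\"al\"a and Kirby \cite{BHHKK}, with small sets in place of finite ones.

\begin{proposition}\label{p:iso}
Let $X$ be a basis, and let $Z_1,\dots,Z_k\subseteq X$ have infinite intersection. Then $U=X\cup[Z_1]\cup\dots\cup[Z_k]$ is isolating.
\end{proposition}

\begin{proof}
We may take $N=M_i$, with $i$ large.

Let $k=1$, and write $Z=Z_1$. Put $S_0=M_i\cap[Z]$ and $A=X_i\cup S_0$, and let $\sigma\in\Sigma_0$ fix $A$. Then $\spn{\sigma M_i}=\spn{X_i}$, so
\[
\sigma M_i\cap[Z]=\sigma M_i\cap[Z\cap X_i]=S_0 .
\]
For large $j$, the part $S_2=M_j\cap[Z]$ is closed in $M_j$, hence rational by Theorem \ref{t:rat}. It spans $\spn{Z\cap X_j}$. So $(M_i,S_2)$ and $(\sigma M_i,S_2)$ are free pairs. By Proposition \ref{p:free} and Corollary \ref{c:gen}, some isomorphism between small rational parts extends $\sigma\res M_i$ and fixes $S_2\cup X_j$. This settles the case $k=1$.

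Together with Corollary \ref{c:gen} and Lemma \ref{l:ext}, it has the following consequence. If $Y,Y'\subseteq X$ are disjoint finite sets of the same size, then some member of $\Sigma_0$ exchanges them and fixes $[X\setminus(Y\cup Y')]$ pointwise. We call it a {\em swap} of $Y$ and $Y'$.

Let $k>1$. Let $\pi$ swap $Y=X_i\setminus Z_k$ with a set $Y'\subseteq\bigcap_sZ_s\setminus X_i$. Then $\pi N\subseteq[Z_k]$. By induction, $U'=X\cup\bigcup_{s<k}[Z_s]$ is isolating. Let $A'\subseteq U'$ witness this for $N\cup\pi N$, and put $A=A'\cup\pi N\cup X_i$.

Suppose that $\sigma\in\Sigma_0$ fixes $A$. By Lemma \ref{l:ext}, some $\sigma_1\in\Sigma_0$ agrees with $\sigma$ on $N$ and fixes $U'\cup\pi N$. Let
\[
\eta=\sigma_1\pi^{-1}\sigma_1^{-1}\pi .
\]
Then $\eta$ agrees with $\sigma$ on $N$, and fixes $X$. For $s<k$ it fixes $[Z_s\setminus Y']$, since this set and its image under $\pi$ lie in $[Z_s]$. It also fixes $[Z_k\setminus Y']$, since $\pi$ fixes this set pointwise and $\sigma_1$ preserves it.

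Finally, given a large $j$, let $\pi'$ swap $Y'$ with a subset of $\bigcap_sZ_s\setminus X_j$. Then $\pi'$ fixes $N$ and $\sigma N$, which lie in $[X_i]$, and it maps $M_j\cap[Z_s]$ into $[Z_s\setminus Y']$. So $\pi'^{-1}\eta\pi'$ agrees with $\sigma$ on $N$ and fixes $U\cap M_j$.
\end{proof}

Now let $X=\{x_j:j<\omega\}$. Fix an infinite, coinfinite set $X^0\subseteq X$ disjoint from $X_{2n}$. From here on, {\em dimension and independence are taken over $X^0$}, and we put $\cl(A)=[X^0\cup A]$. A {\em flat} is the closure of a finite set of points. Let $\Sigma$ be the pointwise stabiliser of $\cl(\emptyset)$ in $\Sigma_0$.

\begin{proposition}\label{p:sigma}
\
\begin{enumerate}
\item The pointwise stabiliser in $\Sigma$ of a flat $B$ is transitive on the points outside $B$, and on the group elements of dimension $n$ over $B$.
\item Let $Y,Z_1,\dots,Z_k$ be subsets of a finite independent set of points. Suppose that $\sigma\in\Sigma$ fixes $Y$ and each $\cl(Y\cap Z_s)$ pointwise. Then some member of $\Sigma$ agrees with $\sigma$ on $\cl(Y)$ and fixes each $\cl(Z_s)$ pointwise.
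\item If $\bar x,\bar y$ are $n$-tuples of points and $\bar x\bar y$ is independent, then $g\bar x=\bar y$ for some $g\in G$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Write $B=\cl(Y)$ with $Y$ independent, and let $y,y'\notin B$ be points. Extend $X^0\cup Y\cup\{y\}$ and $X^0\cup Y\cup\{y'\}$ to bases. Take a bijection between these bases which moves finitely many points, fixes $X^0\cup Y$, and sends $y$ to $y'$. Its union with $\id_B$ is coherent, by Theorem \ref{t:rat} and Corollary \ref{c:gen}. It extends to a member of $\Sigma$ by Proposition \ref{p:iso} and Lemma \ref{l:ext}.

For group elements $g,g'$, take $n$ distinct points $\bar x$ in $X^0$. Argue in the same way with $g\bar x$ and $g'\bar x$ in place of $y$ and $y'$, adding $g\mapsto g'$ to the map.

(2) By (1), we may assume that the independent set lies in $X\setminus X^0$. Let $f$ be $\sigma$ on $\cl(Y)$, and the identity on $X$ and on each $\cl(Z_s)$. By Proposition \ref{p:iso} and Lemma \ref{l:ext}, it is enough to show that $f$ is coherent.

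Given a large $j$, let $\pi$ swap $X_j\setminus(X^0\cup Y)$ with a subset of $X^0\setminus X_j$. The set $[(X^0\cap X_j)\cup Y]$ contains $M_j\cap\cl(Y)$. It is fixed pointwise by $\pi$ and preserved by $\sigma$. Moreover, $\pi$ maps $X_j$ into $X^0\cup Y$, and $M_j\cap\cl(Z_s)$ into $\cl(Y\cap Z_s)$. So $\pi^{-1}\sigma\pi$ agrees with $f$ on $M_j$. The same argument applies to $f^{-1}$.

(3) This holds for $x_0,\dots,x_{2n-1}$, hence in general by (1).
\end{proof}

Regard $(G,\Omega,\Sigma)$ as a structure, with the group operations, the actions, and predicates for the dimensions of finite tuples. Replace it by a countable elementary substructure, keeping the notation. Then $G$ is still torsion-free, $\Omega$ has infinite dimension, and Proposition \ref{p:sigma} still holds. So do the statements about dimension in Lemma \ref{l:calc}.

For each $k$, fix a flat $B_k$ of dimension $k$. A {\em marker} is a map $\sigma\res B_k$, with $\sigma\in\Sigma$. The group $\Sigma$ acts on markers by composition. Every flat is the image of a marker, and the stabiliser of a marker is the pointwise stabiliser of its image.

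Let $M^+$ be the disjoint union of $G$, $\Omega$, the set of markers, a copy $T$ of $G$, and a copy $\Omega'$ of $\Omega$. The group $G\rtimes\Sigma$ acts on $M^+$. Here $\Sigma$ acts on everything, while $G$ acts on $T$ by left multiplication, on $\Omega'$ by the given action, and trivially elsewhere. Make $M^+$ a structure by naming every orbit of this group on finite tuples. The natural maps
\[
T\times G\to T,\quad(t,g)\mapsto tg,\qquad\qquad T\times\Omega\to\Omega',\quad(t,x)\mapsto tx
\]
are invariant. The set $T$ is a single orbit, and the stabiliser of $1\in T$ is $\Sigma$.

The structure $M^+$ is countable and atomic, in a countable language. Let $\K$ be the class of atomic models of its theory. Every finite tuple in a member of $\K$ has the type of a tuple of $M^+$, with the same extensions. So invariant relations on $M^+$ make sense throughout $\K$, and statements about finite tuples transfer.

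For $t\in T$ and a finite set $Y\subseteq\Omega$, let $\cl_t(Y)$ consist of the elements $a\in\cl(Y)$, their copies $ta$, and the markers with image contained in $\cl(Y)$. For infinite $Y$, take the union over finite subsets.

\begin{lemma}\label{l:models}
Let $N\in\K$ and $t\in T(N)$.
\begin{enumerate}
\item If $Y\subseteq\Omega(N)$ is finite, then $\cl_t(Y)$ is countable.
\item The elementary submodels of $N$ containing $t$ are the sets $\cl_t(Z)$, with $Z\subseteq\Omega(N)$ infinite and independent.
\item If $Z$ is independent and $Z_1,\dots,Z_k\subseteq Z$, then $\cl_t(Z)$ is atomic over $Z\cup\cl_t(Z_1)\cup\dots\cup\cl_t(Z_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ be a marker with image $\cl(Y)$. Every element of $\cl_t(Y)$ is definable over $t,e$, because this is so in $M^+$. This gives (1). An elementary submodel containing $t$ and $Y$ contains such a marker, and hence contains $\cl_t(Y)$. Each of its elements lies in $\cl_t(Y)$ for some finite set $Y$ of its points. So it has the form stated in (2).

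Conversely, let $Z$ be infinite and independent. Take a finite $Y\subseteq Z$, a marker $e$ for $\cl(Y)$, and $a\in N$. Then $a\in\cl_t(Y\bar y)$ for some $\bar y$ independent over $Y$. By Proposition \ref{p:sigma}(1), $\bar y$ has the same type over $t,e$ as a tuple from $Z$. So the type of $a$ over $t,e$ is realised in $\cl_t(Z)$, and the Tarski--Vaught test applies.

For (3), let $\bar a\in\cl_t(Y)$, with $Y\subseteq Z$ finite. Let $\bar c$ consist of $t$, $Y$, and markers for the flats $\cl(Y\cap Z_s)$. The type of $\bar a$ over $\bar c$ is isolated; let $\bar a'$ realise it. Given a finite $W$ with $Y\subseteq W\subseteq Z$, choose markers $\bar e$ for $\cl(W\setminus Y)$ and for the flats $\cl(W\cap Z_s)$. Transfer these finitely many elements to $M^+$, with $t=1$. There, some $\sigma\in\Sigma$ fixes $\bar c$ and sends $\bar a$ to $\bar a'$. By Proposition \ref{p:sigma}(2), it can be chosen to fix $\bar e$ as well. As $W$ was arbitrary, $\bar a$ and $\bar a'$ have the same type over the set in (3).
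\end{proof}

We recall what excellence requires; see \cite{Sh} or \cite{Ba}. The class must have an uncountable model, have amalgamation for countable models, and be $\omega$-stable. In addition, there must be a primary model over the union of every independent system $(N_s:s\subsetneq k)$ of countable models. We use only the following properties of such a system. Its union is atomic, and $N_r\prec N_s$ for $r\subseteq s$. The type of a finite tuple from $N_s$ over $\bigcup_{r\not\supseteq s}N_r$ does not split over some finite subset of $\bigcup_{r\subsetneq s}N_r$.

\begin{proposition}\label{p:exc}
The class $\K$ is excellent, and categorical in every uncountable cardinal.
\end{proposition}

\begin{proof}
By Lemma \ref{l:models}(2), $M^+$ has a proper elementary submodel. Countable atomic models are isomorphic, so a chain of length $\omega_1$ gives an uncountable member of $\K$.

Let $N\in\K$ be countable. A countable extension of $N$ in $\K$ is primary over $N\cup Z$, for a set of points $Z$ independent over $N$, by Lemma \ref{l:models}. By Proposition \ref{p:sigma}(1), the type of $Z$ over $N$ depends only on its size. So, of any two countable extensions, one embeds in the other over $N$, and one with $Z$ infinite is universal. Every countable atomic set lies in a countable atomic model. This gives amalgamation and $\omega$-stability.

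Let $(N_s)$ be an independent system, placed inside a countable model, and fix $t\in T(N_\emptyset)$. Choose $Z_s\subseteq\Omega(N_s)$ maximal independent over $I_s=\bigcup_{r\subsetneq s}\Omega(N_r)$. We claim that $Z_s$ is independent over $J_s=\bigcup_{r\not\supseteq s}\Omega(N_r)$.

We may assume that $s\neq\emptyset$. Let $\bar a$ be a finite tuple from $Z_s$. Choose a finite $Y\subseteq I_s$ such that $\cl_t(Y)$ contains a finite set over which the type of $\bar a$ does not split. Suppose that $\bar a$ is dependent over $Y\bar b$, where $\bar b\in J_s$ is independent over $Y$. Choose $\bar b'\in\Omega(N_\emptyset)$ of the same length, independent over $Y$. Then $\bar b$ and $\bar b'$ have the same type over $\cl_t(Y)$. By nonsplitting, $\bar a$ is dependent over $Y\bar b'\subseteq I_s$. This contradiction proves the claim.

Hence $Z=\bigcup_sZ_s$ is independent, and $N_s=\cl_t(\bigcup_{r\subseteq s}Z_r)$. By Lemma \ref{l:models}, $\cl_t(Z)$ is a countable model atomic over $\bigcup_sN_s$. So it is primary over this set, and $\K$ is excellent.

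A model of size $\aleph_1$ has the form $\cl_t(Z)$ with $|Z|=\aleph_1$. Applying Lemma \ref{l:models}(3) along an enumeration of $Z$ in type $\omega_1$ shows that it is primary over $Z\cup\{t\}$. So $\K$ is $\aleph_1$-categorical. By Shelah's theorem \cite{Sh}, an excellent class which is categorical in one uncountable cardinal is categorical in all of them.
\end{proof}

We can now prove the first two theorems of the introduction. Let $\C$ be a large full model in $\K$, and from now on write $G,\Omega,T$ for the sorts of $\C$.

\begin{proof}[Proof of Theorem \ref{t:A}]
Fix $t\in T$. For a point $x\notin\cl(\emptyset)$, let $q$ be the type of $x$ and let $p$ be the type of $tx$. Both are unbounded. If $N\prec\C$ is bounded and contains $t$, then all $tx$ with $x\in\Omega\setminus N$ have the same type over $N$, by Proposition \ref{p:sigma}(1). So $p$ is quasiminimal. If $\bar x$ is independent in $\Omega$, then $t\bar x$ is independent in $P$. Independent tuples of $P$ of a given length have the same type. So they are exactly the tuples $t'\bar x$, with $t'\in T$ and $\bar x$ independent.

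{\em The level is $n$.} Let $\bar a=t'\bar x$ be an independent $n$-tuple, and let $C\subseteq Q$ be countable. Choose an $n$-tuple $\bar y$ of points independent over $C\bar x$. By Proposition \ref{p:sigma}(3), there is $g$ with $g\bar y=\bar x$. Then $\bar a=t''\bar y$, where $t''=t'g$. Let $Z$ be a countably infinite set of points independent over $C\bar y$. The model $\cl_{t''}(C\cup Z\cup\{y_j:j\ne i\})$ contains $C$ and every $a_j$ with $j\ne i$, but not $a_i$. Dimension in the excellent case of \cite{HLS} refers to the closure given by intersecting models, so $\dim(\bar a/C)=n$.

Now let $x_0,\dots,x_n$ be any independent points, and put $a_i=tx_i$. Let $N$ be a model containing all the $x_i$ and $a_0,\dots,a_{n-1}$. Pick $t'\in T(N)$, and write $t=t'g$. For $i<n$ we have $a_i=t'(gx_i)$, so $gx_i\in N$. By Lemmas \ref{l:calc}(1) and \ref{l:models}(2), $g\in N$. Hence $a_n\in N$. Thus $\dim(a_0\dots a_n/x_0\dots x_n)\le n$.

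{\em The binding group is $G$.} For $g\in G$, let $\hat g$ send $th$ to $tgh$ and $tx$ to $t(gx)$, and fix the other sorts pointwise. It preserves the types of finite tuples, since the corresponding map does so in $M^+$. So $\hat g\in\aut(\C/Q)$, and we have a homomorphism from $G$ to the binding group.

An automorphism fixing $x_0,\dots,x_n$ sends $t$ to some $tg$, and so agrees with $\hat g$ on $a_0,\dots,a_n$. Elements of the binding group are determined by their values on $n+1$ independent points, so the homomorphism is onto. If $g\neq1$, choose $h$ and $x$ with $\dim(h,x/g)=n+1$. By Lemma \ref{l:calc}(3), the pair $(tx,t(gx))=(th^{-1})(hx,hgx)$ is independent in $P$. So $\hat g$ moves a point of $P'$, and the homomorphism is injective.

The group $G$ is torsion-free. Let $H\le G$ have bounded index. In an unbounded family of group elements, each of dimension $n$ over the others, we can find distinct $g_1,\dots,g_4$ in one left coset of $H$. Then $g_1^{-1}g_2$ and $g_3^{-1}g_4$ lie in $H$, and together they have dimension $2n$. By Lemma \ref{l:calc}(2), $H$ is nonabelian.
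\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
Take $n=1$. Then dimension defines a pregeometry $\cl$ on the nonabelian group $G$, and finite sets have countable closures. Let $B\subseteq G$ be finite, and let $g,g'\notin\cl(B)$. Choose a countably infinite set of points $Z$ independent over $Bgg'$, and let $x\in Z$. By Lemma \ref{l:calc}(1), the model $N=\cl_t(Z\cup\{hx:h\in B\})$ contains $B$, and contains neither $g$ nor $g'$. By Proposition \ref{p:sigma}(1), $g$ and $g'$ have the same type over $N$. Full models are model-homogeneous, so an automorphism of $\C$ fixes $B$ and sends $g$ to $g'$.

These properties pass to elementary substructures of the two-sorted structure formed by $(G,\cl)$ and its automorphism group. As $\C$ can be arbitrarily large, we obtain a nonabelian group $H$ with these properties in each uncountable cardinality. For finite $B$, the group $\aut(H/B)$ has a cocountable orbit. So $H$ is quasiminimal.

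To get a pregeometry invariant under all automorphisms of the pure group, let $\cl'(B)$ be the complement of that orbit, and extend $\cl'$ by finite character. Since $\cl'(B)$ is the union of the countable orbits, $\cl'$ is a closure operator. All pairs $(a,b)$ with $a\notin\cl'(B)$ and $b\notin\cl'(Ba)$ are automorphic over $B$. They include the pairs that are $\cl$-independent over $B$, so they all satisfy $a\notin\cl'(Bb)$. This is the exchange property, and $\cl'$ shows that $H$ is non-classical.
\end{proof}

\section{The stable homogeneous case}

Let $\C$ be a large homogeneous model of a stable diagram, and let $(p,q)$ have level $n$. All types and automorphisms are taken over $A$. Closure and dimension now refer to bounded closure in $P$. We shall show that a non-classical subgroup of the binding group produces many types over a countable set. We begin with the group theory, which is a variant of Reineke's argument.

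\begin{lemma}\label{l:grp}
Let $H$ be an unbounded non-classical group.
\begin{enumerate}
\item Every action of $H$ on a bounded set is trivial.
\item There are $a_k,v_k\in H$, for $k<\omega$, such that
\[
a_{k+1}^2=a_k,\qquad a_{k+1}v_ka_{k+1}^{-1}=v_k^{-1},\qquad v_k^4\neq1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cl$ be the pregeometry of $H$. By \cite[Lemma 2.6 and Theorem 2.10]{HLS}, the centre $Z(H)$ lies in $\cl(\emptyset)$, the centraliser of a noncentral element $a$ lies in $\cl(a)$, and $H/Z(H)$ is torsion-free.

Let $a$ be noncentral, let $x\notin\cl(a)$, and put $b=xax^{-1}$. If $b\in\cl(a)$, then any $x'\notin\cl(a,x)$ is automorphic to $x$ over $a,b$. So $x^{-1}x'$ centralises $a$, and $x'\in\cl(a,x)$, which is absurd. Hence $b\notin\cl(a)$, and the conjugacy class of $a$ contains $H\setminus\cl(a)$. It follows that all noncentral elements are conjugate.

So every proper normal subgroup is central. The centre has unbounded index, since the members of a basis lie in distinct cosets. This proves (1).

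A noncentral element is conjugate to its square, so it has a noncentral square root. This gives the $a_k$. A noncentral element $v$ is also conjugate to $v^{-1}\ne v$. The conjugating element is noncentral, hence conjugate to $a_{k+1}$. This gives $v_k$.
\end{proof}

We also need a standard form of stationarity.

\begin{lemma}\label{l:stat}
Let $N\subseteq B\subseteq P$ be bounded, with $N$ closed and of infinite dimension. Let $\bar u,\bar u'$ be finite tuples from $P$ with the same type over $N$, each independent from $B$ over $N$. Then they have the same type over $B$.
\end{lemma}

\begin{proof}
By comparing both with a third realisation, independent from $B\bar u\bar u'$ over $N$, we may assume that $\bar u\bar u'$ is independent from $B$ over $N$. Let $\bar b\in B$ be finite. It lies in the closure of $N_0\bar b_0$, for some finite $N_0\subseteq N$ and some subtuple $\bar b_0$ independent over $N\bar u\bar u'$. By quasiminimality, some automorphism fixes $N_0\bar u\bar u'$ and sends $\bar b_0$ into $N$. It sends $\bar b$ into $N$. So $\bar u$ and $\bar u'$ have the same type over $\bar b$.
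\end{proof}

\begin{proposition}\label{p:many}
Suppose that the binding group has an unbounded non-classical subgroup $H$. Then there is a countable set $R\subseteq P$ over which the tuples in $P^{n+1}$ realise at least $2^{\aleph_0}$ types.
\end{proposition}

\begin{proof}
Automorphisms of $\C$ act on the binding group. Fix an independent tuple $\bar z\in P^{n+1}$. A {\em code} for an element $g$ of the binding group is a tuple from $P$ representing the image of $\bar z$ under $g$ in $P'$. An automorphism fixing $\bar z$ and a code for $g$ fixes $g$. Hence, for $x\in P$, the representatives of $gx$ and of $g^{-1}x$ lie in the closure of $\bar z$, $x$ and the code. For $B\supseteq\bar z$, let $\dim(g/B)$ be the dimension of a code over $B$.

Let $r$ be greatest such that, over every bounded $B\subseteq P$ containing $\bar z$, some element of $H$ has dimension at least $r$. Take $a_k,v_k$ from Lemma \ref{l:grp}. Choose a bounded closed set $N\subseteq P$ of infinite dimension, containing $\bar z$ and codes for all $a_k$ and $v_k$, over which all elements of $H$ have dimension at most $r$. Call $t\in H$ {\em generic} over $B\supseteq N$ if $\dim(t/B)=r$. By Lemma \ref{l:stat} and homogeneity, two elements which are generic over $B$ and automorphic over $N$ are automorphic over $B$.

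The group $\aut(\C/N)$ has boundedly many orbits on the binding group. Let $\mathcal O$ be the set of those orbits which contain a generic element of $H$ over every bounded $B\supseteq N$. It is nonempty. Let $c\in H$, and let $B$ contain a code for $c$. If $t$ is generic over $B$, then so is $tc$, and the orbit of $tc$ depends only on $c$ and the orbit of $t$. This defines a right action of $H$ on $\mathcal O$, which is trivial by Lemma \ref{l:grp}(1).

Fix $t\in H$, generic over $N$, whose orbit is in $\mathcal O$, and let $\bar u$ be a code for $t$. We have shown:
\begin{itemize}
\item[$(*)$] If $t$ is generic over $B$ and $c\in H$ has a code in $B$, then some automorphism fixes $B$ pointwise and sends $t$ to $tc$.
\end{itemize}

Put $b_j=ta_jt^{-1}$. Choose tuples $\bar z_j\in P^{n+1}$, for $j<\omega$, which are jointly independent over $N\bar u$. Let $\bar w_j$ represent $b_j\bar z_j$. Then the $\bar w_j$ are also jointly independent over $N\bar u$. Let $Z_k$ be the union of the closures of the individual entries of $\bar z_0,\dots,\bar z_k$, and define $W_k$ in the same way from $\bar w_0,\dots,\bar w_k$. By symmetry, $t$ is generic over $N\cup Z_k$, and also over $N\cup W_k$.

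By $(*)$, there are automorphisms $\alpha$ fixing $N\cup Z_k$ and $\beta$ fixing $N\cup W_k$, with
\[
\alpha(t)=ta_{k+1},\qquad\beta(t)=tv_k .
\]
The elements $a_{k+1}$ and $v_k$ commute with $a_0,\dots,a_k$, so $\alpha$ and $\beta$ fix $b_0,\dots,b_k$. Hence $\alpha$ preserves $W_k$ and $\beta$ preserves $Z_k$. Therefore $\tau_k=\alpha\beta\alpha^{-1}\beta^{-1}$ fixes $N\cup Z_k\cup W_k$ pointwise. On the other hand, $\tau_k(t)=tv_k^{-2}$, so
\begin{equation}\label{e:move}
\tau_k(b_{k+1})=tv_k^{-4}a_{k+1}t^{-1}\neq b_{k+1}.
\end{equation}

Let $\eta\in2^\omega$. The products $\tau_0^{\eta(0)}\cdots\tau_k^{\eta(k)}$ are eventually constant on $\bar z_j\bar w_j$, with a value depending only on $\eta\res j$. Their limit is an elementary map on $N\cup\bigcup_j\bar z_j\bar w_j$. By homogeneity, it extends to an automorphism $\sigma_\eta$. Since $\bar z_j\bar w_j$ determines $b_j$, \eqref{e:move} shows that $\sigma_\eta(b_{k+1})\neq\sigma_{\eta'}(b_{k+1})$ when $\eta$ and $\eta'$ first differ at $k$.

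Let $R$ consist of $\bar z$, codes for the $a_j$, and all the tuples $\sigma_\eta(\bar z_j\bar w_j)$. This set is countable. Suppose that $\sigma_\eta(\bar u)$ and $\sigma_{\eta'}(\bar u)$ have the same type over $R$. Then an automorphism fixing $R$ sends $\sigma_\eta(t)$ to $\sigma_{\eta'}(t)$. It fixes both $a_j$ and $\sigma_\eta(b_j)=\sigma_\eta(t)a_j\sigma_\eta(t)^{-1}$. So $\sigma_\eta(b_j)=\sigma_{\eta'}(b_j)$ for all $j$, and $\eta=\eta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
Let $R\subseteq P$ be countable. Under the first hypothesis, there are countably many types of finite tuples over $R$. Under the second, note that every type over $R$ of a tuple in $P^{n+1}$ is realised in the closure of $R$ and $n+1$ further independent points. This closure has size less than $2^{\aleph_0}$, since the continuum has uncountable cofinality. In both cases, Proposition \ref{p:many} rules out the first alternative of Fact \ref{f:hls}.
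\end{proof}

One case of the original problem remains. By Proposition \ref{p:many}, an example would need finite sets with closures of size at least $2^{\aleph_0}$.

\begin{question}
Is there a stable homogeneous model with a pair $(p,q)$ of level $n$, for some $n$, whose binding group has an unbounded non-classical subgroup?
\end{question}

\end{document}
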